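\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^N}
\newcommand{\eps}{\epsilon}
\newcommand{\df}{\mathsf{d}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Osc}{\mathcal{O}}
\newcommand{\Res}{\mathcal{R}}

\title{\bf Existence of weak solutions for the compressible\\
Navier--Stokes equations with fractional viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the isentropic compressible Navier--Stokes system on the $N$-dimensional torus, with pressure $\rho^\gamma$ and viscous term $(-\Delta)^su$. We construct global weak solutions satisfying the energy inequality for all data of finite energy, vacuum included, for every $0<s<1$ and every $\gamma>\max\{1,N/(2s)\}$. This is the counterpart of the Lions--Feireisl theorem, whose proof is not available here because the velocity has less than one derivative. The viscosity may be anisotropic and may have rough coefficients. The main tool is a smoothing effect that is absent for $s=1$: the density of every weak solution gains a fraction of a derivative. The same method gives global weak solutions of the Euler alignment system with pressure and a strongly singular kernel in every dimension, provided that the alignment is superlinear or that friction is present.
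\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the system
\begin{equation}\label{model}
\left\{\begin{array}{l}
\partial_t\rho+\nabla\cdot(\rho u)=0,\\[1mm]
\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla\rho^\gamma+(-\Delta)^su=0,\\[1mm]
\rho(\cdot,0)=\rho_0,\qquad (\rho u)(\cdot,0)=m_0,
\end{array}\right.
\end{equation}
for a density $\rho(x,t)\ge0$ and a velocity $u(x,t)\in\R^N$. Here $x\in\T=\R^N/(2\pi\mathbb{Z})^N$, $t>0$, $0<s<1$ and $\gamma>1$. Our goal is to construct global weak solutions in the energy class, for data that may be large and may contain vacuum.

For $s=1$ this is the theorem of Lions \cite{Lions}, extended to the range $\gamma>N/2$ by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP,Feireisl}. The hard point is the passage to the limit in $\rho^\gamma$. The classical argument combines the effective viscous flux with the renormalized continuity equation of DiPerna and Lions \cite{DL}. It needs $\nabla u$ to be an integrable function, and so does the quantitative method of Bresch and Jabin \cite{BJ}. When $s<1$ the energy only places $u$ in $L^2(0,T;H^s)$, and neither argument can start.

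In the incompressible case, Leray's construction works for every $s>0$, see \cite{CDD}. For \eqref{model}, Wang and Zhang \cite{WZ} obtained smooth solutions near equilibrium. Li, Qu, Zeng and Zhang \cite{LQZZ} proved non-uniqueness of weak solutions by convex integration, in a class where the energy inequality is not required. To our knowledge, global existence in the energy class has remained open in dimensions $N\ge2$ for every $s<1$. We prove it for all $0<s<1$ and
\begin{equation}\label{range}
\gamma>\max\Big\{1,\frac{N}{2s}\Big\}.
\end{equation}
This is the condition under which the energy bounds give more than integrability of $\rho|u|^2$. For $s=1$ it becomes the condition of \cite{FNP,Feireisl}.

The method comes from the theory of porous media with nonlocal pressure \cite{CV,BIK,STV}. If inertia is neglected in \eqref{model}, the density solves $\rho_t=\nabla\cdot(\rho\nabla(-\Delta)^{-s}\rho^\gamma)$, which is a diffusion equation. To treat equations of this type, Stan, del Teso and V\'azquez \cite{STV} replace the nonlocal gradient by $\nabla(-\Delta)^{-1}\mathcal{L}_h$, where $\mathcal{L}_h$ is a fractional Laplacian with regularized kernel, such as
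\begin{equation}\label{Lh}
\mathcal{L}_hf(x)=c_N\int_{\R^N}\frac{f(x)-f(x')}{(|x-x'|^2+h^2)^{\frac{N+1}{2}}}\,dx'.
\end{equation}
The divergence of the field $\nabla(-\Delta)^{-1}\mathcal{L}_hf$ is $-\mathcal{L}_hf$, and $\mathcal{L}_h$ satisfies the Stroock--Varopoulos inequality.

We use this field as a \emph{test function} in the momentum equation. The pressure then produces a Stroock--Varopoulos term, which measures the oscillations of $\rho$ below the scale $h$. The inertial term is small because $s>0$, and the viscous term is small because $s<1$. To reach the whole range \eqref{range} the field has to be made nonlinear in $\rho$, and this must be done without renormalizing the continuity equation. We build it from the logarithm of the harmonic extension of $1+\rho$. This logarithm is superharmonic, so the error caused by the nonlinearity has a favourable sign.

Our second contribution concerns the Euler alignment system with pressure, a hydrodynamic model of flocking, see \cite{KMT,Tadmor}. For strongly singular kernels, global smooth solutions have been obtained in one dimension under restrictions on the parameters \cite{CDS}, and near equilibrium \cite{CTT,BMTX}. For regular kernels, weak solutions were produced by convex integration in \cite{CFGS}. We do not know of an earlier large-data existence result with pressure and a strongly singular kernel for $N\ge2$. In Section \ref{sec:align} we obtain one for the superlinear alignment of \cite{Tadmor}, and for linear alignment with friction. For linear alignment without friction our result is only partial, since a defect measure may remain in the vacuum.

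Several other ingredients have precedents. Estimating the pressure with the test function $\nabla\Delta^{-1}b(\rho)$ goes back to \cite{Lions}. Regularity of the density is extracted from the pressure term in the entropy of Bresch and Desjardins \cite{BD}, and in its nonlocal one-dimensional version by Constantin, Drivas and Shvydkoy \cite{CDS}. Both rely on an exact algebraic identity for the viscous term, while we only use its size. Measuring oscillations of $\rho$ by two-point integrals is in the spirit of \cite{BJ}. Our approximating problem is a variant of the first level of the scheme of \cite{FNP}.

\section{Statement of the main results}

We allow a general viscous term. Put $[v]_s=\|(-\Delta)^{s/2}v\|_{L^2(\T)}$, and let $a$ be a symmetric bilinear form on $H^s(\T;\R^N)$ such that, for some $\lambda\ge1$,
\begin{equation}\label{form}
\lambda^{-1}[v]_s^2\le a(v,v)\le\lambda[v]_s^2 .
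\end{equation}
System \eqref{model} is the case $a(v,v)=[v]_s^2$. The energy is
\[
E(\rho,m)=\int_{\T}\Big(\frac{|m|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}\Big)dx,
\]
where $|m|^2/0$ means $0$ if $m=0$ and $+\infty$ otherwise. We call $(\rho_0,m_0)$ \emph{data of finite energy} if $\rho_0\ge0$, $M:=\int\rho_0>0$ and $E_0:=E(\rho_0,m_0)<\infty$. We write $Q_T=\T\times(0,T)$, and $C_w$ denotes weak continuity in time.

\begin{defn}\label{def}
A pair $(\rho,u)$ with $\rho\ge0$ is a weak solution with data $(\rho_0,m_0)$ if the following holds for every $T>0$.

(i) $\rho\in C_w([0,T];L^\gamma)$ and $u\in L^2(0,T;H^s)$. The product $\rho u$ coincides a.e.\ with some $m\in C_w([0,T];L^{2\gamma/(\gamma+1)})$, and $(\rho,m)(0)=(\rho_0,m_0)$.

(ii) For all scalar $\zeta$ and vector $\varphi$ in $C^1(\overline{Q_T})$,
\begin{align}
\Big[\int\rho\,\zeta\,dx\Big]_0^T&=\iint_{Q_T}\rho\,(\partial_t+u\cdot\nabla)\zeta,\label{weak1}\\
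\Big[\int m\cdot\varphi\,dx\Big]_0^T&=\iint_{Q_T}\Big(\rho u\cdot(\partial_t+u\cdot\nabla)\varphi+\rho^\gamma\,\nabla\cdot\varphi\Big)-\int_0^Ta(u,\varphi)\,dt.\label{weak2}
\end{align}

(iii) The energy inequality holds:
\begin{equation}\label{energy}
E(\rho(T),m(T))+\int_0^Ta(u,u)\,dt\le E_0 .
\end{equation}
\end{defn}

Constant test functions show that mass and total momentum are conserved.

\begin{theorem}[\textbf{Existence}]\label{ThmExist}
Let $N\ge1$ and $0<s<1$, and assume \eqref{range} and \eqref{form}. For all data of finite energy there exists a weak solution, defined for all $t\ge0$.
\end{theorem}

\begin{theorem}[\textbf{Smoothing effect}]\label{ThmSmooth}
Under the same assumptions there is $\beta=\beta(N,s,\gamma)>0$ such that every weak solution satisfies
\begin{equation}\label{smooth}
\int_0^T\|\rho^{\gamma/2}(t)\|_{H^\beta(\T)}^2\,dt\le C(N,s,\gamma,\lambda,M,E_0,T)\qquad\text{for all }T>0 .
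\end{equation}
\end{theorem}

\begin{remark}
(a) Condition \eqref{form} requires neither isotropy nor regular coefficients. For $s=1$, by contrast, the result of \cite{BJ} needs the anisotropy to be small.

(b) Estimate \eqref{smooth} asks for no regularity of $\rho_0$. It has no analogue for $s=1$, where oscillations of the initial density persist in time \cite{Serre}.
\end{remark}

\section{Functional setting}

\subsection{Notation}

Integrals in $x$ and $x'$ are over $\T$, $|z|$ is the distance from $z$ to $0$ on $\T$, and $\gamma'=\gamma/(\gamma-1)$. The symbols $\nabla$ and $\Delta$ act on $x$ unless otherwise indicated. We abbreviate
\[
\df f=f(x)-f(x').
\]
Constants $C$ may depend on the fixed parameters of the problem and on $M$, $E_0$, $T$. They never depend on the scales $y,h,\delta,\eta$ or on the approximation parameters $\eps,n$.

We use the embeddings $H^b\subset L^j$ for $2\le j<\infty$ and $b\ge N(\frac12-\frac1j)$, and $C^b\subset H^s$ for $b>s$. We also use the parabolic Gagliardo--Nirenberg inequality
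\begin{equation}\label{GN}
\|g\|_{L^{2+4/N}(Q_T)}^2\le C\Big(\sup_t\|g(t)\|_{L^2}^2+\|\nabla g\|_{L^2(Q_T)}^2\Big).
\end{equation}

\subsection{The regularized operator and the Poisson kernel}

Let $P_y=e^{-y\sqrt{-\Delta}}$ be the Poisson semigroup on $\T$. Its kernel $K_y$ is the periodization of $c_Ny(|z|^2+y^2)^{-(N+1)/2}$. It is positive and even, and it has integral one. With this constant $c_N$, the operator \eqref{Lh} acts on periodic functions by
\[
h\,\mathcal{L}_h=I-P_h .
\]
The following bounds hold for $j\ge1$:
\begin{align}
&|\nabla_{z,y}^jK_y(z)|\le C_j\,y^{-j}K_y(z)&&\text{for }y>0,\label{K1}\\
&C^{-1}\le y^{-1}(|z|+y)^{N+1}K_y(z)\le C&&\text{for }0<y\le1,\label{K2}\\
&K_y\le C,\qquad|\nabla_{z,y}^jK_y|\le C_j\,e^{-y}&&\text{for }y\ge1.\label{K3}
\end{align}
The first two are read off the periodized sum, and the third off the Fourier series.

For a density $0\le\rho\in L^\infty(0,T;L^\gamma)$ and $0<h\le1$ we define
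\[
\Osc_h[\rho]=\iint_{Q_T}\rho^\gamma\log\frac{1+\rho}{1+P_h\rho}.
\]
Since $P_h\rho$ is bounded, this is well defined with values in $(-\infty,+\infty]$. It controls oscillations through the Stroock--Varopoulos inequality for $\mathcal{L}_h$ of \cite[Section 3.2]{STV}, whose short proof is included below.

\begin{lemma}\label{LemSV}
For all $h,\eta\in(0,1]$,
\[
\int_0^T\!\!\iint K_h(x-x')\,|\df(\rho^{\gamma/2})|^2\,dx\,dx'\,dt\le C\big(\eta+\eta^{-1}\Osc_h[\rho]\big).
\]
\end{lemma}

\begin{proof}
Put $\psi(b)=b^\gamma/(1+b)$ and $\Psi(b)=\int_0^b\sqrt{\psi'}$. Note that
\[
\psi(b)\le b^{\gamma-1},\qquad\psi'(b)\ge(\gamma-1)\frac{b^{\gamma-1}}{1+b}.
\]
We use $\log\tau\ge1-1/\tau$, then the symmetry of $K_h$, and then the bound $(\Psi(b)-\Psi(c))^2\le(\psi(b)-\psi(c))(b-c)$, which follows from the Cauchy--Schwarz inequality. This gives
\[
\Osc_h[\rho]\ge\iint_{Q_T}\psi(\rho)\,(\rho-P_h\rho)=\frac12\int_0^T\!\!\iint K_h\,\df\psi(\rho)\,\df\rho\ge\frac12\int_0^T\!\!\iint K_h\,|\df\Psi(\rho)|^2 .
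\]
For $b\ge\eta$ we have $\psi'(b)\ge\frac{\gamma-1}{2}\,\eta\,b^{\gamma-2}$. Hence
\[
|b^{\gamma/2}-c^{\gamma/2}|\le\eta^{\gamma/2}+C\eta^{-1/2}|\Psi(b)-\Psi(c)|\qquad\text{for all }b,c\ge0 .
\]
The lemma follows because $\eta^\gamma\le\eta$.
\end{proof}

\subsection{Weighted increments}

Let $\rho\ge0$ have mass $M$. For $y>0$ we set
\[
S(x,y)=1+P_y\rho(x),\qquad\Gamma_y(x,x')=\frac{K_y(x-x')\,\rho(x)\rho(x')}{S(x,y)},
\]
and we define the seminorm
\[
\J_y[v]=\Big(\iint\Gamma_y\,|\df v|^2\,dx\,dx'\Big)^{1/2}.
\]
Although $\Gamma_y$ contains two densities, it behaves like a single one.

\begin{lemma}\label{LemGamma}
(a) For all $y>0$ we have $\int\Gamma_y\,dx'\le\rho(x)$ and $\int\Gamma_y\,dx\le C\rho(x')$. In particular,
\begin{equation}\label{Jcrude}
\J_y[v]\le C\|\sqrt\rho\,v\|_{L^2}.
\end{equation}
(b) For $0<y\le1$ we have
\[
\iint\Gamma_y\,|x-x'|^2\,dx\,dx'\le Cy,\qquad\int\frac{\rho}{P_y\rho}\,dx\le C.
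\]
\end{lemma}

\begin{proof}
The first bound in (a) is the inequality $P_y\rho\le S$. For $y\ge1$ the second one follows from \eqref{K3}.

Let $y\le1$. By \eqref{K2}, $P_y\rho\ge C^{-1}y^{-N}\int_B\rho$ on every ball $B$ of radius $y$. Therefore
\[
\int_B\frac{\rho}{P_y\rho}\,dx\le Cy^N .
\]
The function $g_j(z)=(|z|+y)^{-j}$ changes at most by a factor $2^j$ when $z$ moves by at most $y$. So $g_j(x-x')$ is bounded by $2^j$ times the average of $g_j(x_0-x')$ over $x_0\in B_y(x)$. By Fubini's theorem,
\[
\int g_j(x-x')\,\frac{\rho(x)}{P_y\rho(x)}\,dx\le C\int g_j(z)\,dz .
\]
The right-hand side is at most $C/y$ for $j=N+1$, and at most $C$ for $j=N-1$ and for $j=0$. Since $K_y\le Cy\,g_{N+1}$ and $K_y|z|^2\le Cy\,g_{N-1}$, these three cases give the three remaining bounds.
\end{proof}

\subsection{A logarithmic version of the nonlocal gradient}

For $0<\delta<h\le1$ let $\theta(y)=\min\{(y-\delta)_+,\,h-\delta\}$. We define
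\begin{equation}\label{V}
V(x)=\int_0^\infty\theta(y)\,\nabla\log S(x,y)\,dy .
\end{equation}
If the logarithm is omitted and $\delta=0$, a Fourier computation shows that \eqref{V} equals $h\nabla(-\Delta)^{-1}\mathcal{L}_h\rho$. Up to the factor $h$, this is the field of \cite{STV}.

\begin{lemma}\label{LemV}
The field $V$ is smooth and has the following properties, for $0<\kappa<1$ and $j\ge1$.
\begin{enumerate}
\item \textbf{(Size)} $\|V\|_{C^{1-\kappa}}\le C_\kappa h^\kappa$ and $\|V\|_{C^j}\le C_j\delta^{-j}$.
\item \textbf{(Divergence)} At every point,
\[
-\nabla\cdot V\ge\log\frac{1+P_\delta\rho}{1+P_h\rho}.
\]
\item \textbf{(Material derivative)} Suppose that $\partial_t\rho+\nabla\cdot(\rho v)=0$ in distributions, with $\rho$ and $\rho v$ in $C_w([0,T];L^1)$. Then $V\in C^1(\overline{Q_T})$ and $\|\partial_tV\|_{C^j}\le C_j\delta^{-N-j}\|\rho v\|_{L^1}$. Moreover, for a.e.\ $t$ and every $u\in L^2(\rho\,dx)$,
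\begin{equation}\label{inertia}
\Big|\int\rho u\cdot(\partial_t+v\cdot\nabla)V\,dx\Big|\le C\|\sqrt\rho\,u\|_{L^2}\int_0^\infty\frac{\theta(y)}{y^2}\,\J_y[v]\,dy .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=\log S$. By \eqref{K1} we have $|\nabla^j_{x,y}S|\le C_jy^{-j}S$, and so $|\nabla^j_{x,y}\ell|\le C_jy^{-j}$. For $y\ge1$, \eqref{K3} improves this to $C_je^{-y}$.

\textbf{1.} By interpolation, $\|\nabla\ell(\cdot,y)\|_{C^{1-\kappa}}\le Cy^{\kappa-2}$ for all $y>0$. Since $\theta\le\min\{y,h\}$,
\begin{equation}\label{theta}
\int_0^\infty\theta(y)\,y^{\kappa-2}\,dy\le C_\kappa h^\kappa .
\end{equation}
This is the first bound. The second one holds because $\theta=0$ on $(0,\delta)$.

\textbf{2.} The function $S$ is harmonic in $(x,y)$, so
\[
\Delta\ell+\ell_{yy}=-\frac{|\nabla_{x,y}S|^2}{S^2}\le0 .
\]
We multiply by $\theta\ge0$ and integrate by parts in $y$. The boundary terms vanish and $\theta'$ is the indicator function of $(\delta,h)$. Hence
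\[
-\nabla\cdot V\ge\int_0^\infty\theta\,\ell_{yy}\,dy=-\int_\delta^h\ell_y\,dy=\ell(x,\delta)-\ell(x,h).
\]

\textbf{3.} The continuity equation gives
\[
\partial_tS=-\int\nabla K_y(x-x')\cdot(\rho v)(x')\,dx',
\]
which is continuous in $(x,t)$ together with its $x$-derivatives. By \eqref{K1}--\eqref{K3},
\[
|\nabla^{i+1}\partial_t\ell|\le C_i\,y^{-i-2}(1+y^{-N})\|\rho v\|_{L^1}\qquad\text{for }i\ge0 .
\]
Integration against $\theta$ gives the first two claims. Next, for a constant vector $c$,
\[
(\partial_t+c\cdot\nabla)\nabla\ell=\nabla\Big[\frac1S\int\nabla K_y(x-x')\cdot\big(c-v(x')\big)\rho(x')\,dx'\Big].
\]
By \eqref{K1}, the right-hand side is bounded in modulus by
\[
\frac{C}{y^2S(x,y)}\int K_y(x-x')\,|c-v(x')|\,\rho(x')\,dx' .
\]
At each point $x$ we now choose $c=v(x)$; no derivative of $v$ is involved. We obtain
\[
\Big|\int\rho u\cdot(\partial_t+v\cdot\nabla)V\,dx\Big|\le C\int_0^\infty\frac{\theta(y)}{y^2}\iint\Gamma_y\,|u(x)|\,|\df v|\,dx\,dx'\,dy .
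\]
The Cauchy--Schwarz inequality and Lemma \ref{LemGamma}(a) give \eqref{inertia}.
\end{proof}

\section{The smoothing effect}\label{sec:smooth}

The estimate of this section will be applied to exact solutions, to approximate solutions and to the alignment model. We therefore list what is needed from a density $\rho\ge0$, a velocity $u$ and a dissipative force $F$ on $[0,T]$. For some $\kappa\in(0,1)$, $r>1$ and $k>2$:
\begin{itemize}
\item[(A1)] $\int\rho\,dx=M$ and $E(\rho,\rho u)\le C$ for a.e.\ $t$.
\item[(A2)] $\int_0^T\J_y[u]\,dt\le Cy^\kappa$ for $0<y\le1$.
\item[(A3)] $|\langle F(t),\varphi\rangle|\le f(t)\|\varphi\|_{C^{1-\kappa}}$ for all $\varphi\in C^1(\T)$, where $\|f\|_{L^r(0,T)}\le C$.
\item[(A4)] $\iint_{Q_T}\rho|u|^k\le C$.
\end{itemize}
Condition (A4) is only used to pass to the limit in the convective term.

\subsection{Consequences of the energy inequality}

\begin{lemma}\label{LemA}
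Assume \eqref{range}, \eqref{form}, {\rm(A1)} and $\int_0^Ta(u,u)\,dt\le C$. Then $\|u\|_{L^2(0,T;H^s)}\le C$, and {\rm(A2)--(A4)} hold with $F=a(u,\cdot)$ and
\[
\kappa=\min\Big\{\frac{1}{N+4}\Big(s-\frac N{2\gamma}\Big),\ \frac{1-s}2\Big\}.
\]
\end{lemma}

\begin{proof}
Put $b=s-\frac N{2\gamma}\in(0,1)$, and note that $H^{N/(2\gamma)}\subset L^{2\gamma'}$. The average $\bar u$ of $u$ satisfies
\[
M|\bar u|\le\int\rho|u|\,dx+\|\rho\|_{L^\gamma}\|u-\bar u\|_{L^{\gamma'}}\le C(1+[u]_s).
\]
This gives the first claim.

For (A2) we split $u=u_1+u_2$, where $u_1$ contains the frequencies $|\xi|\le L$ and $L\ge1$. Then
\[
\|\nabla u_1\|_{L^\infty}\le CL^{1+N/2}[u]_s,\qquad\|\sqrt\rho\,u_2\|_{L^2}\le C\|u_2\|_{L^{2\gamma'}}\le CL^{-b}[u]_s .
\]
By Lemma \ref{LemGamma},
\[
\J_y[u]\le C\big(y^{1/2}L^{1+N/2}+L^{-b}\big)[u]_s .
\]
For $L=y^{-1/(N+4)}$ the first summand equals $L^{-1}$, so $\J_y[u]\le Cy^{b/(N+4)}[u]_s$.

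Condition (A3) holds with $f=C[u]_s$ and $r=2$, because $1-\kappa>s$.

For (A4), since $b>0$ we can pick $j>2$ with $H^s\subset L^{j\gamma'}$. With $k=4-4/j>2$, H\"older's inequality gives
\[
\int\rho|u|^k\,dx\le\Big(\int\rho|u|^2dx\Big)^{1-2/j}\Big(\int\rho|u|^jdx\Big)^{2/j}\le C\|u\|_{H^s}^2 .\qedhere
\]
\end{proof}

\subsection{The pressure estimate}

We allow the mass to be transported by a perturbed velocity $u+w$. Given a pressure $0\le p\in L^1(Q_T)$, the residual of the momentum equation is
\begin{equation}\label{residual}
\Res[\varphi]=\Big[\int\rho u\cdot\varphi\,dx\Big]_0^T-\iint_{Q_T}\Big(\rho u\cdot\big(\partial_t+(u+w)\cdot\nabla\big)\varphi+p\,\nabla\cdot\varphi\Big)+\int_0^T\langle F,\varphi\rangle\,dt .
\end{equation}

\begin{proposition}\label{PropKey}
Assume {\rm(A1)--(A3)}. Suppose that $\partial_t\rho+\nabla\cdot(\rho(u+w))=0$, where $\rho$, $\rho u$ and $\rho w$ belong to $C_w([0,T];L^1)$ and $\sqrt\rho\,w\in L^2(Q_T)$. Let $0<\delta<h\le1$, and let $V$ be given by \eqref{V}. Then
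\begin{equation}\label{key}
\iint_{Q_T}p\,\log\frac{1+P_\delta\rho}{1+P_h\rho}\le Ch^\kappa+C(1+|\log\delta|)\,\|\sqrt\rho\,w\|_{L^2(Q_T)}+|\Res[V]| .
\end{equation}
\end{proposition}

\begin{proof}
Since $p\ge0$, part 2 of Lemma \ref{LemV} bounds the left-hand side by $-\iint p\,\nabla\cdot V$. By \eqref{residual}, this quantity equals
\[
\Res[V]-\Big[\int\rho u\cdot V\,dx\Big]_0^T-\int_0^T\langle F,V\rangle\,dt+\iint_{Q_T}\rho u\cdot\big(\partial_t+(u+w)\cdot\nabla\big)V .
\]
The second and third terms are at most $Ch^\kappa$, by (A1), (A3) and part 1 of Lemma \ref{LemV}. By \eqref{inertia} and \eqref{Jcrude}, the last term is at most
\[
C\int_0^\infty\frac{\theta(y)}{y^2}\Big(\int_0^T\J_y[u]\,dt+\|\sqrt\rho\,w\|_{L^2(Q_T)}\Big)dy .
\]
The bound (A2) also holds for $y\ge1$, by \eqref{Jcrude} and (A1). We conclude with \eqref{theta} and the inequality $\int_0^\infty\theta(y)y^{-2}dy\le1+|\log\delta|$.
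\end{proof}

\subsection{Proof of Theorem \ref{ThmSmooth}}

Let $(\rho,u)$ be a weak solution. By \eqref{energy} and Lemma \ref{LemA}, Proposition \ref{PropKey} applies with $w=0$ and $p=\rho^\gamma$. The field $V$ is admissible in \eqref{weak2}, so $\Res[V]=0$.

Let $\delta\to0$ along a sequence for which $P_\delta\rho\to\rho$ a.e. Fatou's lemma, applied to $\rho^\gamma\log(1+P_\delta\rho)\ge0$, gives
\[
\Osc_h[\rho]\le Ch^\kappa\qquad\text{for }0<h\le1 .
\]
We apply Lemma \ref{LemSV} with $\eta=h^{\kappa/2}$. In terms of the Fourier coefficients of $g=\rho^{\gamma/2}$, the result reads
\[
\int_0^T\sum_{\xi\in\mathbb{Z}^N}\big(1-e^{-h|\xi|}\big)|\hat g(\xi,t)|^2\,dt\le Ch^{\kappa/2}.
\]
Multiply by $h^{-1-2\beta}$, with $\beta=\kappa/5$, and integrate over $0<h<1$. We obtain $\int_0^T[g]_\beta^2\,dt\le C$. Since $g$ is bounded in $L^\infty(0,T;L^2)$, this proves \eqref{smooth}. \qed

\section{Construction of weak solutions via approximating problems}\label{sec:exist}

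We add a small diffusion to the continuity equation and a small linear term to the pressure, and we project the momentum equation onto a finite-dimensional space. All parameters will be tied to a single $\eps\in(0,1)$, so only one limit is needed.

With Section \ref{sec:align} in mind, we work with a general force. Let $X_n$ be the space of real vector-valued trigonometric polynomials with frequencies $|\xi|\le n$, and let $\Pi_n$ be the orthogonal projection onto it. We assume that, for every $n$,
\begin{equation}\label{Fhyp}
\begin{gathered}
F:C(\T)\times X_n\to X_n^*\ \text{ is Lipschitz on bounded sets,}\\
\langle F[\rho,u],u\rangle\ge0\ \text{ whenever }\rho\ge0 .
\end{gathered}
\end{equation}
For Theorem \ref{ThmExist} we take $F[\rho,u]=a(u,\cdot)$.

\subsection{The approximating problem}

We look for $\rho>0$ and $u(t)\in X_n$ such that, for all $\varphi\in X_n$,
\begin{equation}\tag{$P_{\eps n}$}\label{Papprox}
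\left\{\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho(u+w))=0,\qquad w=-\eps^2\nabla\log\rho,\qquad p=\rho^\gamma+\eps\rho,\\
&\frac d{dt}\int\rho u\cdot\varphi\,dx=\int\Big(\rho u\cdot\big((u+w)\cdot\nabla\big)\varphi+p\,\nabla\cdot\varphi\Big)dx-\langle F[\rho,u],\varphi\rangle,\\
&\rho(0)=P_\eps\rho_0,\qquad\Pi_n(\rho u)(0)=\Pi_nP_\eps m_0 .
\end{aligned}\right.
\end{equation}
The first equation is $\partial_t\rho+\nabla\cdot(\rho u)=\eps^2\Delta\rho$.

\begin{proposition}\label{PropApprox}
Assume \eqref{Fhyp}. Problem \eqref{Papprox} has a global solution, which is $C^1$ in $t$ and smooth in $x$, with $\rho>0$ and $\int\rho\,dx=M$. For every $T>0$,
\begin{equation}\label{energyApprox}
E(\rho,\rho u)(T)+\int_0^T\langle F[\rho,u],u\rangle\,dt+\eps^2\iint_{Q_T}\Big(\gamma\rho^{\gamma-2}+\frac\eps\rho\Big)|\nabla\rho|^2\le E_0+C\eps .
\end{equation}
\end{proposition}

The proof is a fixed point argument, given in Appendix \ref{app:galerkin}. From \eqref{energyApprox} we get (A1) and
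\begin{equation}\label{epsbounds}
\iint_{Q_T}|\nabla\rho^{\gamma/2}|^2\le C\eps^{-2},\qquad\iint_{Q_T}\frac{|\nabla\rho|^2}\rho\le C\eps^{-3},\qquad\iint_{Q_T}\rho|w|^2\le C\eps .
\end{equation}
We now fix
\begin{equation}\label{param}
\delta=\exp(-\eps^{-1/4}),\qquad n=\lceil\delta^{-2N-4}\rceil .
\end{equation}
We denote the solution by $(\rho_\eps,u_\eps)$ and put $m_\eps=\rho_\eps u_\eps$.

\subsection{Estimate of the oscillations}

\begin{lemma}\label{LemOsc}
If {\rm(A2)} and {\rm(A3)} hold uniformly in $\eps$, then
\[
\limsup_{\eps\to0}\Osc_h[\rho_\eps]\le Ch^\kappa\qquad\text{for every }0<h\le1 .
\]
\end{lemma}

\begin{proof}
Fix $h$, take $\eps$ so small that $\delta<h$, and drop the index $\eps$. We apply Proposition \ref{PropKey} and estimate the error terms.

\textbf{I. The residual.} By \eqref{Papprox}, $\Res[\varphi]=0$ for all $\varphi\in C^1([0,T];X_n)$. For a general $\varphi$, conditions (A1), (A3) and \eqref{epsbounds} give
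\[
|\Res[\varphi]|\le C\Big(\sup_t\|\varphi\|_{C^1}+\int_0^T\|\partial_t\varphi\|_{L^\infty}\,dt\Big).
\]
We also have $\|g-\Pi_ng\|_{C^1}\le Cn^{-1}\|g\|_{C^{N+3}}$. By parts 1 and 3 of Lemma \ref{LemV},
\[
|\Res[V]|=|\Res[V-\Pi_nV]|\le Cn^{-1}\delta^{-2N-3}\le C\delta .
\]

\textbf{II. The artificial terms.} By \eqref{epsbounds} and \eqref{param},
\[
(1+|\log\delta|)\,\|\sqrt\rho\,w\|_{L^2(Q_T)}\le C\eps^{1/4}.
\]
Since $P_h\rho\le Ch^{-N}$, the part $\eps\rho$ of the pressure contributes at least $-C\eps h^{-N}$ to the left-hand side of \eqref{key}. Therefore
\begin{equation}\label{step2}
\limsup_{\eps\to0}\iint_{Q_T}\rho^\gamma\log\frac{1+P_\delta\rho}{1+P_h\rho}\le Ch^\kappa .
\end{equation}

\textbf{III. Scales below $\delta$.} These are controlled by the artificial diffusion. Let $g=\log(1+\rho)$. Jensen's inequality gives $\log(1+P_\delta\rho)\ge P_\delta g$, so
\begin{equation}\label{step3}
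\iint_{Q_T}\rho^\gamma\log\frac{1+\rho}{1+P_\delta\rho}\le\|\rho^\gamma\|_{L^{1+2/N}(Q_T)}\,\|g-P_\delta g\|_{L^{1+N/2}(Q_T)} .
\end{equation}
The first factor is at most $C\eps^{-2}$, by \eqref{GN} and \eqref{epsbounds}. Since $|\nabla g|^2\le|\nabla\rho|^2/\rho$,
\[
\|g-P_\delta g\|_{L^2(Q_T)}\le\delta\|\nabla g\|_{L^2(Q_T)}\le C\delta\eps^{-3/2}.
\]
Moreover $g$ is bounded in $L^j(Q_T)$ for every finite $j\ge1$, because $g^j\le C_j\rho$. By interpolation, the second factor in \eqref{step3} is at most $C(\delta\eps^{-3/2})^\vartheta$ for some $\vartheta=\vartheta(N)>0$. By \eqref{param}, the right-hand side of \eqref{step3} tends to zero. Adding \eqref{step2} and \eqref{step3} ends the proof.
\end{proof}

\subsection{Existence of a limit. Compactness}

\begin{proposition}\label{PropComp}
Assume that, for every $T$, {\rm(A2)} and {\rm(A3)} hold uniformly in $\eps$. Then, along a sequence $\eps\to0$ and for every $T$,
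\begin{align*}
&\rho_\eps\to\rho&&\text{in }C_w([0,T];L^\gamma),\text{ in }L^\gamma(Q_T),\text{ in }L^2(0,T;L^\gamma),\text{ and a.e.},\\
&m_\eps\to m&&\text{in }C_w([0,T];L^{2\gamma/(\gamma+1)}),\text{ in }L^1(Q_T),\text{ and a.e.}
\end{align*}
Moreover $(\rho,m)(0)=(\rho_0,m_0)$, $m=0$ a.e.\ on $\{\rho=0\}$, and $u_\eps\to m/\rho$ a.e.\ on $\{\rho>0\}$.
\end{proposition}

\begin{proof}
By a diagonal argument it is enough to treat one value of $T$.

\textbf{I. Weak convergence.} By (A1), $\rho_\eps$ is bounded in $L^\infty(0,T;L^\gamma)$ and $m_\eps$ is bounded in $L^\infty(0,T;L^{2\gamma/(\gamma+1)})$. Fix a frequency $\xi$, and let $\eps$ be so small that $n\ge|\xi|$. By \eqref{Papprox}, \eqref{epsbounds} and (A3), the time derivatives of $\hat\rho_\eps(\xi)$ and $\hat m_\eps(\xi)$ are bounded in $L^{\min\{r,2\}}(0,T)$.

The Arzel\`a--Ascoli theorem gives a sequence along which every Fourier coefficient converges uniformly on $[0,T]$. This proves the convergences in $C_w$ and identifies the initial values. It also shows that $P_h\rho_\eps$ and $P_hm_\eps$ converge uniformly on $\overline{Q_T}$ for each $h>0$.

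\textbf{II. Strong convergence of the density.} If $b\ge c\ge0$, then $b^{\gamma/2}-c^{\gamma/2}\ge b^{(\gamma-1)/2}(\sqrt b-\sqrt c)$. Distinguishing the cases $b\le\eta$ and $b>\eta$, we get
\[
|b-c|\le\eta+2\eta^{\frac{1-\gamma}2}(b+c)^{1/2}\,|b^{\gamma/2}-c^{\gamma/2}| .
\]
Lemmas \ref{LemSV} and \ref{LemOsc} give
\[
\limsup_{\eps\to0}\int_0^T\!\!\iint K_h\,|\df(\rho_\eps^{\gamma/2})|^2\le Ch^{\kappa/2}.
\]
By the Cauchy--Schwarz inequality,
\[
\limsup_{\eps\to0}\|\rho_\eps-P_h\rho_\eps\|_{L^1(Q_T)}\le C\eta+C\eta^{\frac{1-\gamma}2}h^{\kappa/4}.
\]
The right-hand side is as small as we wish if we choose first $\eta$ and then $h$. Since $P_h\rho_\eps$ converges, $\rho_\eps$ is a Cauchy sequence in $L^1(Q_T)$.

Lemma \ref{LemOsc} with $h=1$ bounds $\iint\rho_\eps^\gamma\log(1+\rho_\eps)$, so $\rho_\eps^\gamma$ is equi-integrable. Hence $\rho_\eps\to\rho$ in $L^\gamma(Q_T)$. By (A1), the convergence also holds in $L^2(0,T;L^\gamma)$.

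\textbf{III. Strong convergence of the momentum.} Put $R=P_h\rho_\eps$. For $\eta\in(0,1]$ we write
\[
m_\eps=\frac{\rho_\eps P_hm_\eps}{\eta+R}+\frac{m_\eps R-\rho_\eps P_hm_\eps}{\eta+R}+\frac{\eta\,m_\eps}{\eta+R}.
\]
The first term converges in $L^1(Q_T)$, by Steps I and II.

The numerator of the second term is $\int K_h(x-x')\rho_\eps(x)\rho_\eps(x')\,\df u_\eps\,dx'$, and $\eta+R\ge\eta(1+R)$. Its norm in $L^1(Q_T)$ is therefore at most
\[
\eta^{-1}M^{1/2}\int_0^T\J_h[u_\eps]\,dt\le C\eta^{-1}h^\kappa .
\]
For the third term we use $\eta^2/(\eta+R)^2\le\eta/R$ and Lemma \ref{LemGamma}(b):
\[
\int\frac{\eta\,|m_\eps|}{\eta+R}\,dx\le\|\sqrt{\rho_\eps}\,u_\eps\|_{L^2}\Big(\eta\int\frac{\rho_\eps}{R}\,dx\Big)^{1/2}\le C\eta^{1/2}.
\]
Taking $\eta=h^{\kappa/2}$ with $h$ small, we see that $m_\eps$ is a Cauchy sequence in $L^1(Q_T)$.

Along a further subsequence, $\rho_\eps$ and $m_\eps$ converge a.e. By Fatou's lemma $|m|^2/\rho$ is integrable, so $m=0$ a.e.\ on $\{\rho=0\}$. On $\{\rho>0\}$ we have $u_\eps=m_\eps/\rho_\eps\to m/\rho$ a.e.
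\end{proof}

\subsection{The limit is a weak solution}\label{sec:limit}

We now prove Theorem \ref{ThmExist}. By \eqref{energyApprox} and Lemma \ref{LemA}, conditions (A1)--(A4) hold uniformly in $\eps$, so Proposition \ref{PropComp} applies. We may also assume that $u_\eps\rightharpoonup u$ in $L^2(0,T;H^s)$ for every $T$. Since $H^s\subset L^{\gamma'}$ and $\rho_\eps\to\rho$ in $L^2(0,T;L^\gamma)$, we get $m=\rho u$. In particular $u_\eps\to u$ a.e.\ on $\{\rho>0\}$.

By (A4) and Lemma \ref{LemConv} of the Appendix,
\[
\rho_\eps u_\eps\otimes u_\eps\to\rho u\otimes u\quad\text{in }L^1(Q_T).
\]
The pressure $\rho_\eps^\gamma+\eps\rho_\eps$ converges to $\rho^\gamma$ in $L^1(Q_T)$. By \eqref{epsbounds}, the terms $\rho_\eps w_\eps$ and $\rho_\eps u_\eps\otimes w_\eps$ tend to zero in $L^1(Q_T)$. The viscous term is linear and passes to the weak limit.

We thus obtain \eqref{weak1}. We also obtain \eqref{weak2} whenever $\varphi$ is a trigonometric polynomial in $x$ with $C^1$ coefficients in $t$, and such fields are dense in $C^1(\overline{Q_T})$.

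Finally, $E$ and $u\mapsto\int_0^Ta(u,u)\,dt$ are convex and lower semicontinuous. Hence \eqref{energy} follows from \eqref{energyApprox} for every $T$. This completes the proof of Theorem \ref{ThmExist}. \qed

\section{Existence of solutions for the Euler alignment system}\label{sec:align}

We keep the continuity equation and replace the momentum equation by
\begin{equation}\label{align}
\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla\rho^\gamma=-\rho(x)\int\omega(x-x')\,|\df u|^{q-2}\df u\,\rho(x')\,dx'-\sigma\rho|u|^2u .
\end{equation}
Here $q\ge2$, and $\sigma\ge0$ is a friction coefficient. The kernel $\omega$ is even and measurable, and for some $0<s<1$ it satisfies
\[
\lambda^{-1}\le\omega(z)\,|z|^{N+qs}\le\lambda .
\]
The case $q=2$ is the Cucker--Smale alignment, and $q>2$ is the nonlinear alignment studied in \cite{Tadmor}. The dissipation now degenerates at vacuum. In weak form the force is
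\[
\langle F[\rho,u],\varphi\rangle=\frac12\iint\omega(x-x')\,|\df u|^{q-2}\df u\cdot\df\varphi\;\rho(x)\rho(x')\,dx\,dx'+\sigma\int\rho|u|^2u\cdot\varphi\,dx .
\]

\begin{defn}\label{defAlign}
Weak solutions of \eqref{align} are defined as in Definition \ref{def}, with two changes: $u$ is only required to be measurable, and $a(u,\cdot)$ is replaced by $\langle F[\rho,u],\cdot\rangle$ in \eqref{weak2} and \eqref{energy}.
\end{defn}

\begin{theorem}\label{ThmAlign}
Let $N\ge1$, let the data have finite energy, and assume that
\begin{equation}\label{range2}
\gamma>\max\Big\{1,\ \frac{2N}{N+q(1-s)}\Big\}.
\end{equation}
\begin{enumerate}
\item \textbf{(Existence)} If $q>2$ or $\sigma>0$, there exists a global weak solution.
\item \textbf{(Smoothing effect)} Every weak solution satisfies \eqref{smooth}, with $\beta$ and $C$ now also depending on $q$, and $C$ on $\sigma$.
\item \textbf{(The remaining case)} If $q=2$ and $\sigma=0$, there is a pair $(\rho,u)$ that satisfies Definition \ref{defAlign} up to an extra term $\int_{Q_T}\nabla\varphi:d\mathfrak{D}$ on the right-hand side of \eqref{weak2}. Here $\mathfrak{D}$ is a measure with values in the nonnegative symmetric matrices, and
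\begin{equation}\label{defect}
\int_{Q_T}\Big(\int\frac{\rho(x',t)}{|x-x'|^{N+2s}}\,dx'\Big)\,d(\operatorname{tr}\mathfrak{D})(x,t)\le\lambda E_0 .
\end{equation}
In particular, $\mathfrak{D}$ vanishes on every open set where $\rho$ has a positive lower bound.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{range2} holds for every $\gamma\ge2$, whatever the values of $N$, $s$ and $q$.
\end{remark}

\begin{proof}
\textbf{I. The structural bounds.} Since $\omega(z)|z|^q$ is integrable, $F$ satisfies \eqref{Fhyp}. Let $(\rho,u)$ be a weak solution or a solution of \eqref{Papprox}, and put
\[
D(t)=\iint\omega(x-x')\,|\df u|^q\rho(x)\rho(x')\,dx\,dx' .
\]
The energy inequality gives (A1), and it bounds $\int_0^TD\,dt$ and $\sigma\iint\rho|u|^4$.

By \eqref{range2} we can choose $0<\kappa\le s/q$ so small that $b=q(1-s-\kappa)$ is positive and $2N/\gamma<N+b$. Young's convolution inequality then gives
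\begin{equation}\label{young}
\iint|x-x'|^{b-N}|g_1(x)g_2(x')|\,dx\,dx'\le C\|g_1\|_{L^\gamma}\|g_2\|_{L^\gamma}.
\end{equation}
For $y\le1$, \eqref{K2} yields $K_y(z)\le Cy^s|z|^{-N-s}\le Cy^s\omega(z)$. The total mass of $\Gamma_y$ is at most $M$, so by H\"older's inequality $\J_y[u]\le C(y^sD)^{1/q}$. This is (A2).

Next, $\omega\,|\df\varphi|^q\le C|x-x'|^{b-N}\|\varphi\|^q_{C^{1-\kappa}}$. H\"older's inequality and \eqref{young} give
\[
|\langle F,\varphi\rangle|\le C\Big(D^{1-1/q}+\sigma\Big(\int\rho|u|^4dx\Big)^{1/2}\Big)\|\varphi\|_{C^{1-\kappa}} .
\]
This is (A3) with $r=q/(q-1)$. The proof of Theorem \ref{ThmSmooth} used only (A1)--(A3), so part 2 follows. Proposition \ref{PropComp} also applies. We define the limit velocity by $u=m/\rho$ on $\{\rho>0\}$ and $u=0$ elsewhere.

\textbf{II. Limit of the force.} On $\T\times\T\times(0,T)$ consider
\[
f_\eps=\omega(x-x')\,|x-x'|^q\rho_\eps(x)\rho_\eps(x'),\qquad g_\eps=\frac{\df u_\eps}{|x-x'|}.
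\]
The functions $f_\eps$ converge a.e. They also converge in $L^1$, by \eqref{young} and the convergence of $\rho_\eps$ in $L^2(0,T;L^\gamma)$. The functions $g_\eps$ converge a.e.\ where the limit of $f_\eps$ is positive, and $\int f_\eps|g_\eps|^q\le C$.

We apply Lemma \ref{LemConv} with $G(v)=|v|^{q-2}v$. Since $\df\varphi/|x-x'|$ is bounded, the alignment term converges. If $\sigma>0$, the same lemma with $f_\eps=\rho_\eps$, $g_\eps=u_\eps$ and $k=4$ handles the friction term. The lemma also gives the lower semicontinuity needed for \eqref{energy}.

\textbf{III. Proof of part 1.} If $\sigma>0$, then (A4) holds with $k=4$. If $q>2$, let $c=M^{-1}\int m_\eps\,dx$, which is bounded. Since $\omega$ has a positive lower bound, Jensen's inequality gives $\int\rho_\eps|u_\eps-c|^q\,dx\le CD$. So (A4) holds with $k=q$. In both cases the remaining terms pass to the limit as in Section \ref{sec:limit}.

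\textbf{IV. Proof of part 3.} Along a subsequence, $\rho_\eps u_\eps\otimes u_\eps$ converges in the sense of measures. We write the limit as $\rho u\otimes u+\mathfrak{D}$. Fatou's lemma gives $\mathfrak{D}\ge0$, and by (A1) the measure $\mathfrak{D}$ charges no time slice. All other terms converge as before.

Let $\omega_0$ be continuous and even, with $0\le\omega_0\le\omega$. Then
\[
\frac12\iint\omega_0\,|\df u_\eps|^2\rho_\eps(x)\rho_\eps(x')\,dx\,dx'=\int\rho_\eps|u_\eps|^2\,(\omega_0*\rho_\eps)\,dx-\int m_\eps\cdot(\omega_0*m_\eps)\,dx,
\]
and the time integral of the left-hand side is at most $E_0+C\eps$. Both convolutions converge uniformly on $\overline{Q_T}$. We pass to the limit and use the same identity for $(\rho,u)$, whose left-hand side is nonnegative. This gives
\[
\int_{Q_T}(\omega_0*\rho)\,d(\operatorname{tr}\mathfrak{D})\le E_0 .
\]
Letting $\omega_0$ increase to $\lambda^{-1}|z|^{-N-2s}$, we obtain \eqref{defect}. Finally, by the weak continuity of $\rho$ in time, the inner integral in \eqref{defect} is infinite at every point of an open set where $\rho$ has a positive lower bound.
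\end{proof}

\section{Comments and open problems}

\noindent$\bullet$ \textbf{The limit $s\to1$.} The exponent $\kappa$ tends to zero as $s\to1$, because $V$ is small only in norms of order less than one. Our method therefore says nothing about the classical system with a strongly anisotropic viscosity.

\medskip
\noindent$\bullet$ \textbf{The amount of smoothing.} We made no attempt to optimize $\beta$. The acoustic modes of \eqref{model} around $\rho=1$ have growth rates $\mu$ given by $\mu^2+|\xi|^{2s}\mu+\gamma|\xi|^2=0$. This suggests that the best exponent is $\min\{s,1-s\}$ for densities that are bounded above and below.

\medskip
\noindent$\bullet$ \textbf{Smaller values of $\gamma$.} When \eqref{range} fails, the energy bounds do not exclude concentration of kinetic energy. The same obstacle appears for $s=1$.

\medskip
\noindent$\bullet$ \textbf{Linear alignment without friction.} We have not shown that $\mathfrak{D}=0$ in Theorem \ref{ThmAlign}. What is missing is equi-integrability of $\rho|u|^2$ near vacuum, that is, a nonlocal substitute for the estimate of Mellet and Vasseur \cite{MV}.

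\medskip
\noindent$\bullet$ \textbf{Other questions.} We have not treated the whole space, bounded domains or uniqueness.

\section{Appendix}

\subsection{Solvability of the approximating problem}\label{app:galerkin}

We prove Proposition \ref{PropApprox}, following the scheme of \cite{FNP}. In Steps I and III the constants may depend on $\eps$ and $n$.

\textbf{I. Local existence.} The datum $P_\eps\rho_0$ is smooth and positive. For $u\in C([0,\tau];X_n)$, the linear equation $\partial_t\rho+\nabla\cdot(\rho u)=\eps^2\Delta\rho$ has a unique solution $\rho=\mathcal{S}[u]$. It is smooth in $x$, it is $C^1$ in $t$, and it has mass $M$. The maximum principle gives
\[
\rho(x,t)\ge\min\rho(0)\,\exp\Big(-\int_0^t\|\nabla\cdot u\|_{L^\infty}\Big).
\]
For $u$ in a bounded set, the usual energy estimates show that each $H^j$ norm of $\rho$ grows at most exponentially. For $\tau\le1$ they also give
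\[
\sup_{t\le\tau}\|\mathcal{S}[u_1]-\mathcal{S}[u_2]\|_{H^j}\le C_j\,\tau\sup_{t\le\tau}\|u_1-u_2\|_{X_n}.
\]
Define $\mathcal{M}_\rho:X_n\to X_n^*$ by $\langle\mathcal{M}_\rho u,\varphi\rangle=\int\rho u\cdot\varphi\,dx$. On densities with a fixed positive lower bound it is invertible, and its inverse is a Lipschitz function of $\rho$. Let $\mathcal{N}(\rho,u)\in X_n^*$ be the right-hand side of the second line of \eqref{Papprox}. Since $\rho w=-\eps^2\nabla\rho$, the map $\mathcal{N}$ is Lipschitz on bounded sets of pairs $(\rho,u)\in C^1\times X_n$ with $\rho>0$. Hence
\[
u\longmapsto\mathcal{M}_{\mathcal{S}[u](t)}^{-1}\Big(P_\eps m_0+\int_0^t\mathcal{N}(\mathcal{S}[u],u)\,dt'\Big)
\]
is a contraction on a ball of $C([0,\tau];X_n)$ when $\tau$ is small. Its fixed point is $C^1$ in time. It can be continued as long as $\|u(t)\|_{X_n}$ stays bounded.

\textbf{II. Energy.} Taking $\varphi=u(t)$ and using the first equation, we get
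\[
\frac d{dt}\int\frac{\rho|u|^2}2\,dx=\int p\,\nabla\cdot u\,dx-\langle F[\rho,u],u\rangle .
\]
For $H(\rho)=\frac{\rho^\gamma}{\gamma-1}+\eps(\rho\log\rho-\rho+1)$ we have
\[
\frac d{dt}\int H(\rho)\,dx=-\int p\,\nabla\cdot u\,dx-\eps^2\int H''(\rho)|\nabla\rho|^2\,dx .
\]
At $t=0$ we have $\int\rho|u|^2=\int P_\eps m_0\cdot u$. By the Cauchy--Schwarz and Jensen inequalities,
\[
E(\rho,\rho u)(0)\le E(P_\eps\rho_0,P_\eps m_0)\le E_0 .
\]
The term $\eps\int(\rho\log\rho-\rho+1)$ is nonnegative, and at $t=0$ it is at most $C\eps$, with $C$ depending only on $N$, $\gamma$ and $E_0$. Adding the two identities gives \eqref{energyApprox}.

\textbf{III. Continuation.} By \eqref{energyApprox}, $\rho(t)$ stays in a weakly compact subset of $L^\gamma$ consisting of nonnegative functions of mass $M$. The functional $\int\rho|v|^2dx$ attains its minimum over $\rho$ in this set and $v$ in the unit sphere of $X_n$. The minimum is positive, because a nonzero trigonometric polynomial vanishes only on a null set. So the kinetic energy bounds $\|u(t)\|_{X_n}$, and the solution is global. \qed

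\subsection{A convergence lemma}

\begin{lemma}\label{LemConv}
Let $0\le f_\eps\to f$ in $L^1$ and a.e. Let $g_\eps\to g$ a.e.\ on $\{f>0\}$, and suppose that $\int f_\eps|g_\eps|^k\le C$. Then $\int f|g|^k\le\liminf\int f_\eps|g_\eps|^k$. Moreover, $f_\eps G(g_\eps)\to fG(g)$ in $L^1$ for every continuous $G$ such that $G(v)=o(|v|^k)$ as $|v|\to\infty$.
\end{lemma}

\begin{proof}
The first claim is Fatou's lemma. If $G$ is bounded, then $f_\eps G(g_\eps)\to fG(g)$ a.e., and the sequence is dominated by $Cf_\eps$, which converges in $L^1$. So the convergence holds in $L^1$. In general, given $\eta>0$, we write $G=G_1+G_2$ with $G_1$ bounded and continuous and $|G_2(v)|\le\eta|v|^k$. The contribution of $G_2$ is at most $C\eta$.
\end{proof}

\end{document}
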